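\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{proof}{\noindent{\bf Proof} \hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1} \hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\Po}{{\rm Po}}
\newcommand{\frag}{{\rm frag}}
\newcommand{\cross}{{\rm cross}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\cq}{{\mathcal Q}}
\newcommand{\cu}{{\mathcal U}}
\newcommand{\ph}{\varphi}

\title{Forests are the least connected bridge-addable class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
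A class of graphs is \emph{bridge-addable} if it is closed under adding an edge between two components.
Chapuy and Perarnau showed that a uniform random $n$-vertex graph from such a class is connected with
probability at least $e^{-1/2}+o(1)$, which matches forests in the limit.
We prove the conjectured exact form of this result: for every $n$, the probability of being connected is at least
that for a random forest, and indeed the number of components is stochastically at most that of a random forest.
The same holds for weighted random graphs.
The key step is to show that a uniform random forest with $m$ edges can be extended to one with $m+1$ edges,
which answers a question of Martin and Yeo.
We also show that the expected number of vertices outside a largest component is at most $1+O(n^{-1/2})$.
This proves a conjecture of McDiarmid, with an error term of the best possible order.
\end{abstract}

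\section{Introduction}
\label{sec.intro}

Call a class $\ca$ of labelled graphs \emph{bridge-addable} if $G+uv \in \ca$ whenever $G \in \ca$ and the
vertices $u,v$ lie in different components of $G$. The new edge is then a \emph{bridge}, that is, it lies on no cycle.
If $\ca$ is closed under deleting bridges as well, it is \emph{bridge-alterable}.
Forests and planar graphs form bridge-alterable classes, while the graphs with a perfect matching form a class
which is bridge-addable but not bridge-alterable.

This section reviews earlier work on uniform random graphs from a bridge-addable class, and states our results in
that setting. Section~\ref{sec.rwg} gives the general statements, for weighted random graphs.
The exact results are proved in Section~\ref{sec.exact} and the asymptotic ones in Section~\ref{sec.asympt}.
\medskip

\noindent
{\em Background results for uniform random graphs}

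Write $\ca_n$ for the set of graphs in $\ca$ on $[n]=\{1,\ldots,n\}$, and $\ca_n^k$ for those with exactly $k$ components.
The notation $R_n \in_u \ca$ means that $R_n$ is uniform on $\ca_n$, which is assumed to be non-empty.
Let $\kappa(G)$ be the number of components of $G$, and let $\frag(G)$ be the number of vertices outside a largest component.
We write $X \leq_s Y$ if $\pr(X \geq t) \leq \pr(Y \geq t)$ for all $t$.
In this section $\ca$ is bridge-addable, $R_n \in_u \ca$, and $F_n \in_u \cf$, where $\cf$ is the class of forests.

McDiarmid, Steger and Welsh~\cite{msw05} proved that $\kappa(R_n) \leq_s 1+\Po(1)$, where $\Po$ denotes a Poisson
random variable. Thus $R_n$ is connected with probability at least $e^{-1}$.
For forests the probability tends to $e^{-1/2}$, by a theorem of R\'enyi~\cite{renyi59}, and it was conjectured
in~\cite{msw06} that always
\begin{equation} \label{eqn.msw}
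 \liminf_{n \to \infty} \pr(R_n \mbox{ is connected}) \geq e^{-1/2}.
\end{equation}
Weaker constants were obtained by Balister, Bollob\'as and Gerke~\cite{bbg08} and by Norin~\cite{norin}.
The bridge-alterable case was settled by Addario-Berry, McDiarmid and Reed~\cite{amr} and by Kang and
Panagiotou~\cite{kp}, and McDiarmid~\cite{cmcd12} extended it to weighted random graphs and to the distribution of $\kappa(R_n)$.
Finally Chapuy and Perarnau~\cite{cp19} proved~(\ref{eqn.msw}) in full, and showed that
$\limsup \pr(\kappa(R_n) > t) \leq \pr(\Po(\frac12) \geq t)$ for each fixed integer $t$.
In~\cite{cp20} they described the classes which come close to the bound.

These results leave open the following exact statement
(see Conjecture~1.2 of~\cite{bbg10}, Conjecture~5.1 of~\cite{amr} and Conjecture~1.2 of~\cite{cmcd16}).

\begin{conjecture} \label{conj.exact}
For every $n$, $\;\pr(R_n \mbox{ is connected}) \geq \pr(F_n \mbox{ is connected})$.
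\end{conjecture}

The closest result we know is due to McDiarmid~\cite{cmcd16}. It applies to bridge-alterable classes, and gives the
lower bound $\min_{0.48n \leq t \leq n} \pr(F_t \mbox{ is connected})$.

Less is known about the fragment. It is shown in~\cite{cmcd12} that $\E[\frag(R_n)]<2$, and that
$\limsup \E[\frag(R_n)] \leq 1$ if $\ca$ is bridge-alterable.
Conjecture~6.1(b) of that paper asserts that the second bound holds for all bridge-addable classes.
Conjecture~6.2 there asserts that, for a bridge-alterable class and every $n$, both
$\kappa(R_n) \leq_s \kappa(F_n)$ and $\E[\frag(R_n)] \leq \E[\frag(F_n)]$; the same question is raised for bridge-addable classes.
\medskip

\noindent
{\em New results for uniform random graphs}

We show that, for every bridge-addable class $\ca$ and all $1 \leq k<n$,
\begin{equation} \label{eqn.ratio-u}
 \frac{|\ca_n^{k+1}|}{|\cf_n^{k+1}|} \leq \frac{|\ca_n^{k}|}{|\cf_n^{k}|}.
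\end{equation}
It follows that
\begin{equation} \label{eqn.stoch-u}
 \kappa(R_n) \leq_s \kappa(F_n) \;\; \mbox{ for every } n.
\end{equation}
This proves Conjecture~\ref{conj.exact}, and we shall see that equality holds there only when $\ca_n=\cf_n$.
It also proves the first half of Conjecture~6.2 of~\cite{cmcd12}, without assuming that bridges can be deleted.
The proof does not use~\cite{cp19}, and so it gives a new and short proof of~(\ref{eqn.msw}).

For the fragment we show that, for every bridge-addable class,
\begin{equation} \label{eqn.frag-u}
 \E[\frag(R_n)] \leq 1+ 14\, n^{-1/2}.
\end{equation}
This proves Conjecture~6.1(b) of~\cite{cmcd12}, and forests show that the order of the error term cannot be improved.
Further, there is an absolute constant $n_0$ such that
$\E[\frag(R_n)] \leq \E[\frag(F_n)]$ whenever $\ca$ is bridge-alterable and $n \geq n_0$.
Thus Conjecture~6.2 of~\cite{cmcd12} holds in its entirety for large $n$.
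We do not prove this last inequality for small $n$, or for general bridge-addable classes.
\medskip

\noindent
{\em Growing a random forest}

Let $F(n,m)$ be uniform on the forests on $[n]$ with $m$ edges, and let $F(n,p)$ be the binomial random graph
$G_{n,p}$ conditioned to have no cycles. Martin and Yeo~\cite[Section 1.4.2]{my} asked whether these random forests
are stochastically increasing in $m$ and in $p$. We show that they are, and~(\ref{eqn.ratio-u}) is a consequence.

\section{Random weighted graphs}
\label{sec.rwg}

We use the model of~\cite{cmcd12}. For a graph $G$, let $e_0(G)$ be the number of bridges and let $\tilde{G}$ be
the result of deleting them all. Fix $\lambda,\nu>0$ and a non-negative function $f$ on bridgeless graphs, and put
\[ \tau(G)= f(\tilde{G})\, \lambda^{e_0(G)} \nu^{\kappa(G)}. \]
The weight of a set of graphs is the sum of the weights of its members.
When $\tau(\ca_n)>0$, we write $R_n \in_\tau \ca$ if $\pr(R_n=G)=\tau(G)/\tau(\ca_n)$ for each $G \in \ca_n$.
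This covers the uniform distribution, and the random-cluster model conditioned to lie in $\ca$.

From now on $\alpha=\nu/\lambda$, and $F_n$ is the random forest on $[n]$ with $\pr(F_n=F)$ proportional to
$\alpha^{\kappa(F)}$. This is the distribution which $\tau$ induces on $\cf_n$ if edgeless graphs have positive weight.
Theorems~2.1 and~2.3 of~\cite{cmcd12} state that
\begin{equation} \label{eqn.poisson}
 \kappa(R_n) \leq_s 1+\Po(\alpha) \;\; \mbox{ if } \ca \mbox{ is bridge-addable and } R_n \in_\tau \ca;
\end{equation}
and that, as $n \to \infty$, $\kappa(F_n)$ converges in distribution and in expectation to $1+\Po(\alpha/2)$.

We give the non-asymptotic results first. Here is our main theorem.

\begin{theorem} \label{thm.main}
Let $\ca$ be bridge-addable, let $n \geq 1$, and let $R_n \in_\tau \ca$. Then the ratio
\[ \frac{\pr(\kappa(R_n)=k)}{\pr(\kappa(F_n)=k)} \]
is non-increasing in $k$ for $1 \leq k \leq n$. Hence $\kappa(R_n) \leq_s \kappa(F_n)$, and in particular
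$\E[\kappa(R_n)] \leq \E[\kappa(F_n)]$ and
\begin{equation} \label{eqn.conn}
 \pr(R_n \mbox{ is connected}) \geq \pr(F_n \mbox{ is connected}).
\end{equation}
Equality holds in~(\ref{eqn.conn}) only if $R_n$ and $F_n$ have the same distribution.
\end{theorem}

It rests on a result about forests alone.
A forest \emph{on} a set $V$ has vertex set exactly $V$.
A real-valued function $\ph$ on the forests on $V$ is \emph{increasing} if $\ph(F) \leq \ph(F')$ whenever $F \subseteq F'$.
An \emph{up-set} is a set of forests whose indicator function is increasing, that is, a bridge-addable set of forests.

\begin{theorem} \label{thm.forests}
If $\ph$ is an increasing function on $\cf_n$ and $1 \leq k<n$, then
\[ \frac{1}{|\cf_n^{k+1}|} \sum_{F \in \cf_n^{k+1}} \ph(F) \; \leq \; \frac{1}{|\cf_n^{k}|} \sum_{F \in \cf_n^{k}} \ph(F). \]
\end{theorem}

In the language of posets, $\cf_n$ has the normalised matching property.

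\begin{corollary} \label{cor.coupling}
There is a coupling with $F(n,0) \subset F(n,1) \subset \cdots \subset F(n,n-1)$.
For $0<p<p'<1$ there is a coupling with $F(n,p) \subseteq F(n,p')$.
\end{corollary}

Now we turn to asymptotic results. By Theorem~\ref{thm.main} and the limits for $\kappa(F_n)$ quoted above,
the bounds in Theorem~2.4 of~\cite{cmcd12} hold for every bridge-addable class. For example,
$\liminf \pr(R_n \mbox{ is connected}) \geq e^{-\alpha/2}$.
The next theorem does the same for the bound on the fragment in Theorem~2.5 of~\cite{cmcd12}, and adds an error term.

\begin{theorem} \label{thm.frag}
If $\ca$ is bridge-addable and $R_n \in_\tau \ca$, then
\[ \E[\frag(R_n)] \leq \alpha + c\, n^{-1/2}, \;\; \mbox{ where } \; c= \tfrac{\sqrt2}{4}\, \alpha\, \E[(2+\Po(\alpha))^3]. \]
On the other hand, there is a constant $c'=c'(\alpha)>0$ such that $\E[\frag(F_n)] \geq \alpha+c' n^{-1/2}$ for all large $n$.
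\end{theorem}

For $\alpha=1$ we have $c=37\sqrt2/4<14$, which gives~(\ref{eqn.frag-u}).

\begin{theorem} \label{thm.frag2}
For each $\alpha>0$ there is an $n_0$ such that, if $n \geq n_0$, $\ca$ is bridge-alterable and $R_n \in_\tau \ca$, then
$\E[\frag(R_n)] \leq \E[\frag(F_n)]$.
\end{theorem}

\section{Proofs for non-asymptotic results}
\label{sec.exact}

The proof of Theorem~\ref{thm.forests} has two stages.
First we compare two-component forests with trees, by two inequalities which are both tight when $\ph$ is constant.
One is the usual double count of bridges, and the other is new.
Then we apply these inequalities to pairs of components in a forest with $k+1$ components, and find a non-negative
combination in which the component sizes cancel. No assumption is made on the sign of $\ph$.

\subsection{From two components to one}

We distinguish a root vertex and give it a real weight $\theta$, so that it can be split in half.
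Recursive splitting at the root was used by Luczak and Winkler~\cite{lw} to grow uniform random trees one leaf at a time.
The identity~(\ref{eqn.split}) below was suggested by the cubic splitting probabilities in their process for
binary trees (see also~\cite{ccs}).

Let $S$ be a set of $m \geq 0$ vertices, let $0 \notin S$ be the root, and let $\theta>0$.
For a forest $F$ on $S \cup \{0\}$ let $d(F)$ be the degree of $0$.
If $F$ has two components, let $a=a(F)$ be the order of the one which avoids $0$, and let $x=x(F)=\theta+m-a$.
Thus $x$ is the weight of the root component, when the root counts $\theta$ and other vertices count $1$.
For a function $\ph$ on the forests on $S \cup\{0\}$, define
\begin{eqnarray*}
 P(S,\theta,\ph) &=& \sum_T \theta^{d(T)} \ph(T),\\
 Q_1(S,\theta,\ph) &=& \sum_F \theta^{d(F)}\, a x\, \ph(F),\\
 Q_2(S,\theta,\ph) &=& \sum_F \theta^{d(F)}\, x^2 \ph(F),
\end{eqnarray*}
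where $T$ runs over the trees and $F$ over the two-component forests on $S \cup \{0\}$.
Finally let $\rho(m,\theta)=\frac12 m(m-1+2\theta)$.

\begin{lemma} \label{lem.rooted}
If $\ph$ is increasing, then $Q_1 \leq m P$ and $Q_2 \leq \rho(m,\theta) P$.
\end{lemma}

\begin{proof}
For a two-component forest $F$, the sum of $\theta^{d(F+e)}$ over the possible edges $e$ between its components is
$\theta^{d(F)}ax$. Also $\ph(F) \leq \ph(F+e)$, and each tree is $F+e$ for exactly $m$ pairs $(F,e)$. Hence $Q_1 \leq mP$.

Let $D(S,\theta,\ph)=\rho(m,\theta)P-Q_2$. We prove that $D \geq 0$ by induction on $m$, for all $\theta$ and $\ph$ at once.
If $m=0$ then $D=0$. So let $m \geq 1$, and put $\beta=\theta/2$ and $N=\theta+m$.

Colour each edge at the root red or blue. Then $\theta^{d(F)}$ is the sum of $\beta^{d(F)}$ over the colourings.
Every other vertex in the root component takes the colour of the first edge on the path to it from $0$.
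Let $y$ be $\beta$ plus the number of blue vertices, and let $z$ be $\beta$ plus the number of red vertices.
For a two-component forest we have $x=y+z$ and $N=y+z+a$, and so
\begin{equation} \label{eqn.split}
 Nx^2 = \big[(N+2y)z^2+azy\big] + \big[(N+2z)y^2+ayz\big].
\end{equation}
By the symmetry between the colours, the two brackets contribute equally to $NQ_2$.

Group the coloured forests according to the tree $T'$ induced by $0$ and the blue vertices.
Let $W$ be the set of vertices of $S$ outside $T'$, so that $y=\beta+m-|W|$.
Given $T'$, the rest of the forest is an arbitrary two-component forest on $W \cup \{0\}$, and its root component has
weight $z$ when the root counts $\beta$.
The function $\ph_{T'}(F')=\ph(F' \cup T')$ on the forests $F'$ on $W \cup\{0\}$ is increasing, and we have
\begin{equation} \label{eqn.Q}
 N Q_2(S,\theta,\ph) = 2\sum_{T'} \beta^{d(T')} \big[ (N+2y)\, Q_2(W,\beta,\ph_{T'}) + y\, Q_1(W,\beta,\ph_{T'}) \big].
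\end{equation}

There is a matching identity for trees. For $0 \leq j \leq m$ let
\[ u(j)=(N+2y)\rho(j,\beta)+yj, \;\; \mbox{ where } y=\beta+m-j. \]
With $z=\beta+j=N-y$ we have $2\rho(j,\beta)=z^2-z+\beta-\beta^2$, and so
\[ 2u(j)=(N+2y)z^2-Nz+N(\beta-\beta^2)-2\beta^2y. \]
Replacing $j$ by $m-j$ swaps $y$ and $z$. Since $(N+2y)z^2+(N+2z)y^2=N^3$, we find
\[ u(j)+u(m-j)=\tfrac12 N(N^2-N+\theta-\theta^2)=N\rho(m,\theta). \]
Apply this with $j$ the number of red vertices in a coloured tree. Using the symmetry between the colours again,
\begin{equation} \label{eqn.P}
 N\rho(m,\theta)P(S,\theta,\ph) = 2\sum_{T'} \beta^{d(T')}\, u(|W|)\, P(W,\beta,\ph_{T'}).
\end{equation}
Subtract~(\ref{eqn.Q}) from~(\ref{eqn.P}), and use the bound on $Q_1$, to obtain
\[ N D(S,\theta,\ph) \geq 2\sum_{T'} \beta^{d(T')} (N+2y)\, D(W,\beta,\ph_{T'}). \]
The terms with $W \neq S$ are non-negative by induction. In the remaining term $T'$ is the single vertex $0$ and $y=\beta$.
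Writing $D(\theta)$ for $D(S,\theta,\ph)$, we thus have $(m+\theta)D(\theta) \geq 2(m+2\theta)D(\beta)$, that is,
\begin{equation} \label{eqn.halve}
 \frac{D(\theta)}{\theta(m+2\theta)} \geq \frac{D(\beta)}{\beta(m+2\beta)}.
\end{equation}

Now $D(\theta)$ is a polynomial in $\theta$. Each tree has $d(T) \geq 1$, and a two-component forest with $d(F)=0$ has $x=\theta$.
Hence $D(0)=0$ and
\[ D'(0)=\binom{m}{2} \sum_{T:\, d(T)=1} \ph(T) \; - \sum_{F:\, d(F)=1} (m-a)^2 \ph(F). \]
Consider the terms in which the neighbour of $0$ is a given vertex $v$. Deleting $0$ and taking $v$ as the root, we see
that they sum to $D(S \setminus \{v\},1,\ph_v)$, where $\ph_v(F')=\ph(F'+0v)$; here we use $\rho(m-1,1)=\binom m2$.
So $D'(0) \geq 0$ by induction. Halving $\theta$ repeatedly in~(\ref{eqn.halve}) now gives
$D(\theta) \geq \theta(m+2\theta)D'(0)/m \geq 0$.
\end{proof}

\begin{lemma} \label{lem.two}
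Let $\ph$ be an increasing function on the forests on a set $V$ of $s \geq 1$ vertices. Then
\[ \sum_F ab\, \ph(F) \leq (s-1) \sum_T \ph(T), \qquad
   \sum_F (a^2-ab+b^2)\, \ph(F) \leq \binom{s}{2} \sum_T \ph(T), \]
where $T$ runs over the trees on $V$, and $F$ runs over the forests on $V$ with two components, of orders $a$ and $b$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem.rooted} with $\theta=1$ and $m=s-1$. The first bound is immediate.
For the second, sum over the $s$ choices of root: the values $x(F)^2$ add up to $a^3+b^3=s(a^2-ab+b^2)$.
\end{proof}

Adding three times the first inequality to the second gives
\[ \sum_F \ph(F) \leq \frac{(s-1)(s+6)}{2s^2} \sum_T \ph(T), \]
with equality for constant $\ph$. This is already the case $k=1$ of Theorem~\ref{thm.forests}.

\subsection{Proof of Theorem~\ref{thm.forests}}

Fix $1 \leq k<n$ and an increasing function $\ph$ on $\cf_n$, and write $K=k+1$.
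For a symmetric function $g$ of the component orders $s_1,s_2,\ldots$ of a forest, let
\[ \langle g \rangle_j = \sum_{F \in \cf_n^j} g(F)\ph(F). \]
It suffices to find a constant $\gamma$, depending only on $n$ and $k$, such that
\begin{equation} \label{eqn.goal}
 \langle 1 \rangle_k \geq \gamma\, \langle 1 \rangle_K.
\end{equation}
Indeed the constant functions $1$ and $-1$ are both increasing, so~(\ref{eqn.goal}) forces $\gamma=|\cf_n^k|/|\cf_n^K|$.

Let $\Psi$ be a non-negative symmetric function of $k-1$ component orders.
For a forest in $\cf_n^K$ let $\Psi_{ij}$ be its value on the orders other than $s_i$ and $s_j$, and for a forest in
$\cf_n^k$ let $\Psi_i$ be its value on the orders other than $s_i$.

\begin{lemma} \label{lem.merge}
For each such $\Psi$,
\begin{eqnarray}
 \Big\langle \sum_{i<j} s_is_j \Psi_{ij} \Big\rangle_K &\leq& \Big\langle \sum_i (s_i-1)\Psi_i \Big\rangle_k, \label{eqn.I}\\
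 \Big\langle \sum_{i<j} (s_i^2-s_is_j+s_j^2) \Psi_{ij} \Big\rangle_K &\leq& \Big\langle \sum_i \binom{s_i}{2}\Psi_i \Big\rangle_k. \label{eqn.II}
\end{eqnarray}
\end{lemma}

\begin{proof}
Choose a non-empty set $V \subseteq [n]$ and a forest $F_0$ on $[n] \setminus V$ with $k-1$ components.
Apply Lemma~\ref{lem.two} to the function $F \mapsto \ph(F \cup F_0)$, multiply by the value of $\Psi$ on $F_0$,
and sum over $V$ and $F_0$.
\end{proof}

Let $\sigma_r$ be the $r$th elementary symmetric polynomial in the component orders. Thus $\sigma_0=1$, $\sigma_1=n$,
and $\sigma_r=0$ when there are fewer than $r$ components. A superscript $(i)$ or $(ij)$ means that these orders are omitted.
For $r \geq 1$ put
\begin{eqnarray*}
 M_r &=& \sum_i s_i^2\, \sigma_{r-1}^{(i)} \;=\; n\sigma_r-(r+1)\sigma_{r+1},\\
 N_r &=& \sum_i s_i(s_i-1)\, \sigma_{r-1}^{(i)} \;=\; (n-r)\sigma_r-(r+1)\sigma_{r+1}.
\end{eqnarray*}
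On $\cf_n^K$, for $1 \leq r \leq k$, we have
\begin{eqnarray*}
 \sum_{i<j} s_is_j(s_i+s_j)\sigma_{r-1}^{(ij)} &=& rM_{r+1},\\
 \sum_{i<j} (s_i^2+s_j^2)\sigma_{r-1}^{(ij)} &=& (K-r)M_r,\\
 \sum_{i<j} s_is_j\sigma_{r-1}^{(ij)} &=& \binom{r+1}{2}\sigma_{r+1}.
\end{eqnarray*}
When defining $\Psi$, write $s$ for $n$ minus the sum of its $k-1$ arguments, so that $s$ is the total order of the omitted components.
Take $\Psi=s\sigma_{r-1}$ in~(\ref{eqn.I}) and $\Psi=2\sigma_{r-1}$ in~(\ref{eqn.II}).
The right sides minus the left sides are, respectively,
\begin{eqnarray*}
 \Delta_r &=& \langle N_r \rangle_k - \langle rM_{r+1} \rangle_K \;\geq\; 0,\\
 \Delta'_r &=& \langle N_r \rangle_k - \langle 2(K-r)M_r-r(r+1)\sigma_{r+1} \rangle_K \;\geq\; 0.
\end{eqnarray*}
Their difference involves only forests with $K$ components. With $b_r=rn+(r+1)(2K-r)$,
\[ \Delta'_r-\Delta_r = \langle\, b_r\sigma_{r+1}-2n(K-r)\sigma_r-r(r+2)\sigma_{r+2} \,\rangle_K. \]
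Define a tridiagonal $k \times k$ matrix $L$ by
\[ (Lc)_r = b_rc_r-2n(k-r)c_{r+1}-(r^2-1)c_{r-1} \qquad (1 \leq r \leq k), \]
noting that $c_0$ and $c_{k+1}$ have coefficient zero.
Since $\sigma_1=n$, and $\sigma_{k+2}=0$ on $\cf_n^K$, each vector $c \in {\mathbb R}^k$ satisfies
\begin{equation} \label{eqn.L}
 \Big\langle \sum_{r=1}^k (Lc)_r\,\sigma_{r+1} \Big\rangle_K = \sum_{r=1}^k c_r(\Delta'_r-\Delta_r) + 2n^2k\,c_1 \langle 1 \rangle_K.
\end{equation}
Inequalities between vectors below are meant to hold in every coordinate.

\begin{lemma} \label{lem.matrix}
Suppose that there are a number $\gamma_0>0$ and vectors $w>0$ and $g \geq 0$ in ${\mathbb R}^k$, none depending on $\ph$,
such that $Lw>g$ and
\begin{equation} \label{eqn.base}
 \gamma_0 \langle 1 \rangle_k \geq \Big\langle \sum_{r=1}^k g_r\sigma_{r+1} \Big\rangle_K + \sum_{r=1}^k w_r\Delta_r.
\end{equation}
Then~(\ref{eqn.goal}) holds.
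\end{lemma}

\begin{proof}
We claim that $Lv \geq 0$ implies $v \geq 0$. If not, choose $r$ to minimise $v_r/w_r$, and call the minimum $-t<0$.
The vector $v+tw$ is non-negative and vanishes in coordinate $r$. The off-diagonal entries of $L$ are at most $0$, so
$(L(v+tw))_r \leq 0$. This contradicts $Lv \geq 0$ and $Lw>0$.

By the claim $L$ is invertible, and $c=L^{-1}g$ satisfies $0 \leq c \leq w$. Now~(\ref{eqn.L}) and~(\ref{eqn.base}) give
\[ \gamma_0\langle 1 \rangle_k - 2n^2k\,c_1\langle 1 \rangle_K \geq \sum_{r=1}^k \big( (w_r-c_r)\Delta_r+c_r\Delta'_r \big) \geq 0, \]
which is~(\ref{eqn.goal}) with $\gamma=2n^2kc_1/\gamma_0$.
\end{proof}

It remains to choose $\gamma_0$, $w$ and $g$. We use different choices on the two sides of $K=n/2$.
\medskip

\noindent
{\em Case 1: $2K \leq n$.}
Let $w_r=r!/(n)_{r+1}$, where $(n)_j=n(n-1)\cdots(n-j+1)$. On $\cf_n^k$ we have a telescoping sum
\[ \sum_{r=1}^k w_rN_r = \sum_{r=1}^k \left( \frac{r!\,\sigma_r}{(n)_r}-\frac{(r+1)!\,\sigma_{r+1}}{(n)_{r+1}} \right) = 1. \]
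On $\cf_n^K$ we have $\sum_{r=1}^k rw_rM_{r+1}=\sum_{r=1}^k g_r\sigma_{r+1}$, where
\[ g_r = nrw_r-(r^2-1)w_{r-1} = w_r\left(\frac nr+r^2-1\right)>0. \]
Thus~(\ref{eqn.base}) holds at equality with $\gamma_0=1$. Also
\[ (Lw-g)_r=(r+1)(2K-r)w_r-2n(k-r)w_{r+1}. \]
This is positive for $r=k$. For $r<k$ we have $w_{r+1}=w_r(r+1)/(n-r-1)$, and so
\[ (Lw-g)_r = \frac{(r+1)w_r}{n-r-1}\,\big( (r+1)(n-2K+r)+n \big)>0. \]

\noindent
{\em Case 2: $2K>n$.}
Let $w_r=(r-1)!/n^r$, and let
\[ \Psi=1-\sum_{r=1}^k w_r\, s\, \sigma_{r-1}. \]
To see that $\Psi \geq 0$, pick vertices from $[n]$ independently and uniformly.
Then $w_rs\sigma_{r-1}$ is the probability that the first $r-1$ picks lie in distinct members of the $k-1$ given
components, and the $r$th pick lies in none of them. These events are disjoint for different $r$.
We may therefore use $\Psi$ in~(\ref{eqn.I}), which yields
\[ (n-k)\langle 1 \rangle_k-\langle \sigma_2 \rangle_K-\sum_{r=1}^k w_r\Delta_r \geq 0. \]
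This is~(\ref{eqn.base}) with $\gamma_0=n-k$ and $g=(1,0,\ldots,0)$. Finally,
\[ (Lw)_1=\frac{b_1-2(k-1)}{n}=\frac{n+2K+2}{n}>1, \]
and for $2 \leq r \leq k$
\[ (Lw)_r=w_r\big(b_r-2r(k-r)-(r+1)n\big)=w_r\big(2K-n+r(r+1)\big)>0. \]

In both cases Lemma~\ref{lem.matrix} applies, and Theorem~\ref{thm.forests} is proved.
\hspace*{\fill}$\Box$\medskip

\begin{proofof}{Corollary~\ref{cor.coupling}}
Strassen's theorem~\cite{strassen} says that random elements $X,Y$ of a finite poset can be coupled with $X \leq Y$ if
$\E[\ph(X)] \leq \E[\ph(Y)]$ for all increasing $\ph$.
So by Theorem~\ref{thm.forests} we can couple $F(n,m) \subset F(n,m+1)$ for each $m$, and we use these couplings as the
steps of a Markov chain.
Given that it has $m$ edges, $F(n,p)$ is distributed as $F(n,m)$.
The probability that it has $m$ edges is proportional to $|\cf_n^{n-m}|\,(p/(1-p))^m$, so its number of edges is
stochastically increasing in $p$. The second statement now follows from the first.
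\end{proofof}

\subsection{Proof of Theorem~\ref{thm.main}}
\label{subsec.reduce}

We reduce to forests by the method of Balister, Bollob\'as and Gerke~\cite[Lemma 2.1]{bbg08}, keeping track of the weights.

Fix a bridgeless graph $G_0$ on $[n]$, and let $H$ be a forest consisting of a spanning tree of each component of $G_0$.
Replacing the edges of $G_0$ by those of $H$ gives a bijection from the graphs $G$ with $\tilde{G}=G_0$ to the forests on
$[n]$ which contain $H$. It preserves the vertex sets of the components, and it commutes with adding an edge between components.
Hence the graphs $G \in \ca_n$ with $\tilde{G}=G_0$ correspond to an up-set $\cu \subseteq \cf_n$.
Since $e_0(G)=\kappa(G_0)-\kappa(G)$, these graphs have weight
\[ \tau(G)=f(G_0)\lambda^{\kappa(G_0)}\alpha^{\kappa(G)}. \]
This proves the following lemma.

\begin{lemma} \label{lem.reduce}
Let $\ca$ be bridge-addable, let $R_n \in_\tau \ca$, and suppose that $\pr(\tilde{R}_n=G_0)>0$.
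Given $\tilde{R}_n=G_0$, the partition of $[n]$ into components of $R_n$ is distributed as that of $F_n$ given
$F_n \in \cu$, where $\cu$ is a non-empty up-set whose members all contain $H$.
If $\ca$ is bridge-alterable, then $\cu$ consists of all the forests which contain $H$.
\end{lemma}

For an up-set $\cu \subseteq \cf_n$ let $\cu^k=\cu \cap \cf_n^k$. Then
\begin{equation} \label{eqn.density}
 \frac{\pr(\kappa(F_n)=k \mid F_n \in \cu)}{\pr(\kappa(F_n)=k)} = \frac{|\cu^k|}{|\cf_n^k|} \cdot \frac{1}{\pr(F_n \in \cu)},
\end{equation}
and this is non-increasing in $k$ by Theorem~\ref{thm.forests}.
By Lemma~\ref{lem.reduce}, the ratio in Theorem~\ref{thm.main} is an average of such sequences, so it too is non-increasing.
Hence $\pr(\kappa(R_n)=k)-\pr(\kappa(F_n)=k)$ is non-negative up to some value of $k$ and non-positive afterwards.
These differences sum to $0$, so $\kappa(R_n) \leq_s \kappa(F_n)$.

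Suppose that equality holds in~(\ref{eqn.conn}). Each sequence~(\ref{eqn.density}) starts at a value at least $1$, so
each one occurring in the average must start at $1$, and is then identically $1$.
In particular $\cu$ contains the edgeless forest. Hence $\cu=\cf_n$ and $G_0$ has no edges, and $R_n$ is distributed as $F_n$.
\hspace*{\fill}$\Box$

\section{Proofs of asymptotic results}
\label{sec.asympt}

In this section implied constants depend only on $\alpha$.
Let a forest on $[n]$ have component orders $s_1 \geq \cdots \geq s_\kappa$, so that $\frag=n-s_1$.
Let $\cross=\sum_{i<j}s_is_j$ be the number of pairs of vertices in different components.
Since $2\,\cross=n^2-\sum_i s_i^2$, we have
\begin{equation} \label{eqn.Y}
 \frag=\frac{\cross}{n}+Y, \;\; \mbox{ where } \; Y=\frac{1}{2n}\Big(\frag^2+\sum_{i \geq 2}s_i^2\Big).
\end{equation}
The first term is handled by double counting bridges, as in~\cite{cmcd12}. For the second we use the next lemma.

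\begin{lemma} \label{lem.quartic}
If $\cu \subseteq \cf_n$ is an up-set and $1 \leq k<n$, then
\[ \sum_{F \in \cu^{k+1}} \sum_{i \neq j} s_i^2s_j^2 \leq \sqrt2\, n^{5/2}\, |\cu^k|. \]
\end{lemma}

\begin{proof}
The left side is the size of the set $\cq$ of tuples $(F,p,p',q,q')$ in which $F \in \cu^{k+1}$, the vertices $p,p'$
lie in one component, and the vertices $q,q'$ lie in another.
Let $\ell$ and $\ell'$ be the numbers of vertices on the paths from $p$ to $p'$ and from $q$ to $q'$.

Send such a tuple to $(F+p'q',p,q)$. In $F+p'q'$ the path from $p$ to $q$ has $\ell+\ell'-1$ edges, and we recover the
tuple once we know which of them is new. Therefore
\[ \sum_{\cq} \frac{1}{\ell+\ell'-1} \leq n^2|\cu^k|. \]
Next, send a tuple together with a vertex $v$ on the path from $p$ to $p'$ to $(F+vq',p,p',q)$.
This map is injective: in $F+vq'$, the vertex $v$ is the point of that path nearest to $q$, and $q'$ follows $v$ on the way to $q$.
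Therefore $\sum_{\cq}\ell \leq n^3|\cu^k|$, and the same holds for $\ell'$.
The Cauchy--Schwarz inequality now gives $|\cq|^2 \leq 2n^5|\cu^k|^2$.
\end{proof}

\begin{lemma} \label{lem.moments}
Let $\E_{\cu}$ denote expectation for $F_n$ conditioned to lie in a non-empty up-set $\cu$. For each function $g \geq 0$,
\begin{eqnarray*}
 \E_{\cu}[g(\kappa)\,\cross] &\leq& \alpha n\, \E_{\cu}[g(\kappa+1)],\\
 \E_{\cu}[g(\kappa)\,Y] &\leq& \tfrac{\sqrt2}{4}\,\alpha\, n^{-1/2}\, \E_{\cu}[(\kappa+1)^3g(\kappa+1)].
\end{eqnarray*}
\end{lemma}

\begin{proof}
Adding an edge shows that $\sum_{F \in \cu^{k+1}}\cross(F) \leq n|\cu^k|$.
Multiply by $\alpha^{k+1}g(k+1)$ and sum over $k$ to obtain the first bound.
Since $\frag^2 \leq (\kappa-1)\sum_{i \geq 2}s_i^2$ and $s_1 \geq n/\kappa$, we have
\[ Y \leq \frac{\kappa}{2n}\sum_{i \geq 2}s_i^2 \leq \frac{\kappa^3}{4n^3}\sum_{i \neq j}s_i^2s_j^2. \]
So the second bound follows in the same way from Lemma~\ref{lem.quartic}.
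\end{proof}

For a forest $H$ on $[n]$ with $h$ edges, let $\E_H$ denote expectation for $F_n$ given that $F_n \supseteq H$.
Adding an edge gives a bijection between pairs (forest containing $H$, possible edge between two of its components) and
pairs (forest containing $H$, one of its edges outside $H$).
So $\E_H[\cross]=\alpha\,\E_H[n-\kappa-h]$, and by~(\ref{eqn.Y})
\begin{equation} \label{eqn.EH}
 \E_H[\frag]=\frac{\alpha}{n}\big(n-h-\E_H[\kappa]\big)+\E_H[Y].
\end{equation}
When $h=0$ there is no conditioning, and we drop the subscript.
\medskip

\begin{proofof}{Theorem~\ref{thm.frag}}
By Lemma~\ref{lem.reduce}, for the upper bound it is enough to consider $\E_{\cu}[\frag]$.
Use~(\ref{eqn.Y}) and Lemma~\ref{lem.moments} with $g \equiv 1$, and then apply~(\ref{eqn.poisson}) to $\cu$.

For the lower bound, (\ref{eqn.poisson}) and~(\ref{eqn.EH}) give $\E[\frag]=\alpha+\E[Y]-O(1/n)$.
For $n/4 \leq j \leq n/3$, Stirling's formula shows that the number of forests with two components, of orders $j$ and $n-j$, is
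\[ \binom nj j^{j-2}(n-j)^{n-j-2}=\Theta(n^{-5/2}) \cdot n^{n-2}. \]
Each of them has $Y=j^2/n \geq n/16$. Also $F_n$ is a tree with probability at least $e^{-\alpha}$.
Summing over $j$ gives $\E[Y]=\Omega(n^{-1/2})$.
\end{proofof}

\subsection{Proof of Theorem~\ref{thm.frag2}}

By Lemma~\ref{lem.reduce}, we must show that $\E_H[\frag] \leq \E[\frag]$ for every forest $H$ with $h \geq 1$ edges,
provided that $n$ is large. From~(\ref{eqn.EH}),
\begin{equation} \label{eqn.diff}
 \E[\frag]-\E_H[\frag]=\frac{\alpha h}{n}-\frac{\alpha}{n}\big(\E[\kappa]-\E_H[\kappa]\big)-\big(\E_H[Y]-\E[Y]\big).
\end{equation}
By~(\ref{eqn.poisson}) and Lemma~\ref{lem.moments}, $\E[\kappa]=O(1)$ and $\E_H[Y]=O(n^{-1/2})$.
So~(\ref{eqn.diff}) is positive for large $n$ if $h \geq n^{2/3}$. Assume from now on that $h<n^{2/3}$ and that $n$ is large.

Let ${\bf s}=(s_1,\ldots,s_k)$ be a non-increasing list of positive integers with sum $n$.
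Throw the components of $H$ independently into $k$ boxes, choosing box $j$ with probability $s_j/n$.
Let $P_H({\bf s})$ be the probability that, for every $j$, box $j$ receives exactly $s_j$ vertices.
Write $P_0({\bf s})$ for the same probability when $H$ has no edges.

A forest on $s$ vertices with components of orders $w_1,\ldots,w_b$ lies in exactly $s^{b-2}\prod_i w_i$ trees on the
same vertex set~\cite[Theorem 6.1]{moon}.
Applying this in each box, we see that the number of forests containing $H$, with their components listed so as to have orders ${\bf s}$, is
\[ C_H\, P_H({\bf s}) \prod_{j} s_j^{-2}, \]
where $C_H$ does not depend on ${\bf s}$ or $k$. Put $\xi=P_H({\bf s})/P_0({\bf s})$.
It follows that, for each function $g$ of the component orders,
\begin{equation} \label{eqn.xi}
 \E_H[g]=\E[g\xi]/\E[\xi].
\end{equation}

\begin{lemma} \label{lem.xi}
We have $\; 1-\frac{2h}{n}\,\frag \leq \xi \leq \big(1-\frac{2h}{n}\big)^{-(\kappa-1)}$.
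\end{lemma}

\begin{proof}
Let $Z$ be the set of non-isolated vertices of $H$, so that $|Z| \leq 2h$.
All of $Z$ is at least as likely to land in box $1$ when we throw components of $H$ as when we throw single vertices.
In the latter experiment, given the box totals ${\bf s}$, each vertex misses box $1$ with probability $(n-s_1)/n$.
Hence $P_H({\bf s}) \geq P_0({\bf s})(1-|Z|(n-s_1)/n)$, which is the lower bound.

Let $p_t({\bf x})$ be the probability of box totals ${\bf x}$ when $t$ single vertices are thrown, and let $\mu_t$ be
its maximum over ${\bf x}$. Conditioning on the positions of the vertices in $Z$ gives $P_H({\bf s}) \leq \mu_{n-|Z|}$.
Also $\mu_n=P_0({\bf s})$, because $s_j^x/x!$ is maximised at $x=s_j$.
With ${\bf e}_j$ the $j$th unit vector, for $t \geq 2$
\[ p_{t-1}({\bf x})=\sum_{j=1}^k \frac{x_j+1}{t}\, p_t({\bf x}+{\bf e}_j) \leq \Big(1+\frac{k-1}{t}\Big)\mu_t
   \leq \Big(\frac{t}{t-1}\Big)^{k-1}\mu_t. \]
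Thus $\mu_{n-|Z|} \leq (1-|Z|/n)^{-(k-1)}\mu_n$, which gives the upper bound.
\end{proof}

Since $h/n \leq 1/4$, the upper bound is at most $(1+4h/n)^{\kappa} \leq 1+(4h/n)2^\kappa$.
By~(\ref{eqn.poisson}), (\ref{eqn.Y}) and Lemma~\ref{lem.moments},
\[ \E[2^\kappa]=O(1), \quad \E[\kappa\cdot\frag]=O(1), \quad \E[2^\kappa Y]=O(n^{-1/2}). \]
So Lemma~\ref{lem.xi} yields
\[ \E[\xi]=1+O(h/n), \quad \E[\kappa\xi] \geq \E[\kappa]-O(h/n), \quad \E[Y\xi] \leq \E[Y]+O(hn^{-3/2}). \]
By~(\ref{eqn.xi}), then, $\E_H[\kappa] \geq \E[\kappa]-O(h/n)$ and $\E_H[Y] \leq \E[Y]+O(hn^{-3/2})$.
Hence~(\ref{eqn.diff}) is at least $\alpha h/n-O(hn^{-3/2})$, which is positive for large $n$.
\hspace*{\fill}$\Box$

\section{Concluding remarks}
\label{sec.concl}

For the number of components, forests are now known to be extremal among bridge-addable classes for every $n$ and every
weighting. For the fragment our results are less complete.
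Theorem~\ref{thm.frag} matches forests to within $O(n^{-1/2})$, and Theorem~\ref{thm.frag2} matches them exactly, but only
for bridge-alterable classes and large $n$. The following statement from~\cite{cmcd12} remains open.

\begin{conjecture} \label{conj.frag}
If $\ca$ is bridge-addable, $R_n \in_u \ca$ and $F_n \in_u \cf$, then $\E[\frag(R_n)] \leq \E[\frag(F_n)]$ for every $n$.
\end{conjecture}

Lemma~\ref{lem.two} gives tight inequalities for the weights $ab$ and $a^2-ab+b^2$ on two-component forests.
A natural first step towards Conjecture~\ref{conj.frag} would be a tight inequality for the weight $\min\{a,b\}$.
More generally, consider Lemma~\ref{lem.rooted} with $\theta=1$, and replace the weight $x^2$ by $a\,h(a)$, where $h$ is
non-negative and non-increasing. Is the best constant always attained when $\ph$ is constant?
The weight $\min\{a,b\}$ is of this form.

\end{document}
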